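\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\Os}{O^*}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cP}{{\mathcal P}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf Reconstructing graphs of bounded degree}
\centerline{\Large\bf with $n^{6/5+o(1)}$ distance queries}

\vspace{7mm}
\begin{footnotesize}
\noindent{\bf Abstract.} We give a randomized algorithm that finds all edges of an unknown connected $n$-vertex graph of bounded degree with $n^{6/5+o(1)}$ distance queries. This answers the question of whether the exponent in the $\tilde O(n^{3/2})$ bound of Mathieu and Zhou (2013) can be lowered. For $\delta$-hyperbolic graphs of bounded degree we obtain the bound $(\delta+1)n^{1+o(1)}$, which is near-linear for all bounded-degree expanders and for all bounded-degree graphs of treelength $n^{o(1)}$. Both algorithms repeatedly cut sets of vertices along the layering from a suitable root. The root is located up to an additive error using a breadth-first tree, and the error is then removed by local search.
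\end{footnotesize}

\section{Introduction}

\subsection{Avant-propos}

In the {\it reconstruction problem}, the vertices of a connected unweighted graph $G$ are known and its edges are hidden. An oracle returns the distance between any two given vertices, and the edges must be found with as few queries as possible. The problem comes from network discovery \cite{Be}. Without further assumptions $\Omega(n^2)$ queries are necessary \cite{ReSr}, so the central case is that of bounded degree.

For this case, Mathieu and Zhou \cite{MaZh1} gave a randomized algorithm with $\tilde O(n^{3/2})$ queries. Kannan, Mathieu, and Zhou \cite{KaMaZh} showed that $n^{1+o(1)}$ queries suffice to {\it verify} a proposed graph, and also to reconstruct $G$ if the oracle returns whole shortest paths. They asked whether a near-linear number of distance queries suffices for reconstruction. The known lower bound is $\Omega(n\log n)$, and it already holds for trees \cite{BaGr1}. Near-linear algorithms have been found for outerplanar graphs \cite{MaZh1}, chordal graphs \cite{KaMaZh}, random regular graphs \cite{MaZh2}, and graphs of bounded treelength \cite{BaGr2}, all under the degree bound. To our knowledge, the exponent $3/2$ for general graphs has not been improved.

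The algorithm of \cite{MaZh1} covers the edges by sets of about $\sqrt n$ vertices and queries all pairs within each set. To do better, one would like to split each such set $X$ again, using a vertex whose distances distinguish the elements of $X$. Such a vertex may lie far from $X$. In verification it can be read off the proposed graph. In reconstruction it has to be found, and examining all $n$ candidates for every $X$ again costs $n^{3/2}$ queries.

Our approach to this search partly resembles the method that Chepoi, Dragan, Newman, Rabinovich, and Vax\`es \cite{ChDrNeRaVa} used for embedding graphs into trees, building on \cite{BrChDr,ChDr}. They cut a graph into the spheres around a root, group the vertices into clusters, and replace each cluster by a single support vertex. The result is a tree that preserves all distances up to an additive error governed by the diameter of the clusters. The point for us is that an {\it additive} error is affordable: a vertex that is within $D$ of being optimal can be improved to a local optimum in $D$ steps.

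\subsection{Our results}

We show that every connected graph of bounded degree can be reconstructed with $n^{6/5+o(1)}$ distance queries (Theorem \ref{th:general}), and with $(\delta+1)n^{1+o(1)}$ queries if it is $\delta$-hyperbolic (Theorem \ref{th:hyp}). The second bound is linear in the treelength, whereas the bound of \cite{BaGr2} is exponential in it. Our algorithms always return the correct graph; only the number of queries is random. We do not reach a near-linear bound for all graphs of bounded degree, and that form of the question in \cite{KaMaZh} remains open.

Several ingredients come from earlier work. Covering the edges by smaller and smaller sets, and covering a ball by balls with nearby centers, are ideas of \cite{MaZh1,KaMaZh}, which in turn build on \cite{ThZw}. Lemma \ref{lm:bfs} is a variant of an algorithm of Afshar and Goodrich \cite{AfGo}. Starting a local search from the best of some random points is due to Aldous \cite{Al}. We also use ball growing \cite{Aw} and iterative reweighting \cite{We}. The new steps are the reduction of reconstruction to the local minimization of a radius function, and the two ways of finding a starting point for this minimization.

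\subsection{Preliminaries}

Throughout, $G=(V,E)$ is connected, has $n$ vertices, and has maximum degree at most a known constant $\Delta\ge2$. Its distance function is $d$, and $B(b,r)=\{x: d(b,x)\le r\}$. To {\it query $b$ against} a set $Y$ is to ask for $d(b,y)$ for all $y\in Y$. For a weight function $\nu$ on a subset $Y$ of $V$ and for $B\subseteq V$, we write $\nu(B)$ for the total weight of $B\cap Y$.

We assume that $n$ is large. Hidden constants may depend on $\Delta$, logarithms written $\log$ are binary, and
$$\Os(F):=F\cdot 2^{O(\sqrt{\log n\log\log n})}.$$
We fix the parameters
$$k:=\bigl\lceil 2^{\sqrt{\log n\log\log n}}\bigr\rceil,\qquad \theta:=\frac1{4k},\qquad \kappa:=\Delta^2+1,\qquad \gamma:=4\kappa .$$
Note that $|B(b,2)|\le\kappa$ for every vertex $b$.

An event holds {\it with high probability} if, for any prescribed $a$, its failure probability is at most $n^{-a}$ once the constant $c$ in our sampling rates is large enough. We intersect only polynomially many such events. We use the following consequence of Bernstein's inequality: if $Z$ is a sum of independent random variables with values in $[0,u]$ and $\tau>0$, then
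\begin{equation}\label{eq:bern}
\Pr\Bigl[\,|Z-{\mathbb E}Z|>\tfrac12\max\{{\mathbb E}Z,\tau\}\Bigr]\le 2e^{-\tau/(10u)}.
\end{equation}
If a randomized subroutine fails to return an object of the promised kind, which can always be checked, we give up and query all pairs. No pair is queried twice, so no run uses more than $n^2$ queries. Hence our high-probability bounds also hold in expectation.

\section{Preliminary results}

This section shows how to obtain a breadth-first tree of the hidden graph, and reduces reconstruction to finding local minima of certain functions on $V$.

\subsection{Layerings and support vertices}

The {\it layering} from a vertex $a$ is the partition of $V$ into the spheres $L^i(a)=\{x:d(a,x)=i\}$. Every edge lies in one sphere or joins two consecutive spheres. A {\it BFS-tree} with root $a$ is a spanning tree of $G$ in which the vertices of $L^i(a)$ have depth $i$.

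\begin{lemma}\label{lm:bfs}
For any vertex $s$, a BFS-tree with root $s$ can be found with $O(n\log^2n)$ queries, with high probability.
\end{lemma}

\begin{proof}
Call a pair $(X,a)$ with $a\in X$ {\it closed} if $X$ contains every shortest path from $a$ to a vertex of $X$. The pair $(V,s)$ is closed. For a closed pair with $|X|\ge2$ we construct recursively a tree on $X$ that consists of edges of $G$ and preserves the distances from $a$. For $b\in X$, let
$$S(b):=\{x\in X: d(a,x)=d(a,b)+d(b,x)\}.$$

Let $b\neq a$. A vertex on a shortest path from $b$ to $x\in S(b)$ lies on a shortest path from $a$ to $x$ through $b$, so $(S(b),b)$ is closed. If a shortest path from $a$ to $x\in X$ meets $S(b)$, then $x\in S(b)$, so $(X\setminus S(b),a)$ is closed too. Querying $a$ and $b$ against $X$ gives $S(b)$ and a neighbor $b'$ of $b$ that is closer to $a$; this neighbor lies in $X\setminus S(b)$. The trees for the two smaller pairs and the edge $bb'$ form the required tree.

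It remains to choose $b$. The set $S(b)\setminus\{b\}$ is the union of the sets $S(b'')$ over the at most $\Delta$ neighbors $b''\in X$ of $b$ in the next sphere. Start at $a$, and move to such a neighbor with the largest set until, for the first time, $|S(b)|\le|X|/2$. Then
$$|S(b)|\ge\max\{1,(|X|/2-1)/\Delta\}\ge|X|/(4\Delta).$$
So some $b$ has $|S(b)|/|X|\in[1/(4\Delta),1/2]$. Query $a$ and $\lceil c\log n\rceil$ random vertices of $X$ against $X$. With high probability, this estimates all the ratios $|S(b)|/|X|$ within $1/(16\Delta)$. We can therefore select a vertex whose ratio lies in $[1/(8\Delta),3/4]$. The recursion has depth $O(\log n)$, and each of its levels takes $O(n\log n)$ queries.
\end{proof}

In the {\it layering partition} used in \cite{ChDrNeRaVa}, two vertices of $L^i(s)$ belong to the same {\it cluster} if they are joined by a path avoiding the spheres of smaller index. This definition refers to the hidden edges, whereas the following partition needs only a spanning tree.

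\begin{lemma}\label{lm:pieces}
Let $1\le\beta\le n$ be an integer and let $D:=(\Delta+1)\beta$. Given a spanning tree of $G$, one can partition $V$, without queries, into connected sets with at least $\beta$ and at most $D$ vertices each.
\end{lemma}

\begin{proof}
Root the tree. While at least $\beta$ vertices remain, take a deepest vertex whose subtree has at least $\beta$ vertices, and cut off this subtree. It has at most $1+\Delta(\beta-1)\le\Delta\beta$ vertices. If some vertices are left at the end, they form a connected set of size less than $\beta$, which we add to the last subtree.
\end{proof}

We call these sets {\it pieces}. In each piece $P$ we fix a {\it support vertex} $\sigma(P)$, and we write $\sigma(x):=\sigma(P)$ for $x\in P$. Since pieces have diameter at most $D$,
\begin{equation}\label{eq:support}
|d(b,x)-d(b,\sigma(x))|\le D\qquad\mbox{for all } b,x\in V.
\end{equation}

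\subsection{Covers and good balls}

An {\it $(m,\omega)$-cover} is a family $\cX$ of subsets of $V$ such that every edge has both ends in some member, every member has at most $m$ vertices, and every vertex lies in at most $\omega$ members. Given such a cover, we find the neighbors of a vertex $b$ by querying $b$ against the members that contain it. Thus $B(b,2)$ can be found with $O(m\omega)$ queries.

Let $m\ge k(\Delta+1)$, and let $Y$ be a nonempty set of at most $m$ vertices. Let $\nu$ be a probability distribution on $Y$ such that $\nu(y)\ge1/(2|Y|)$ for all $y\in Y$. A ball $B(b,r)$, given by its center and radius, is {\it good} if
$$0<\nu(B(b,r+1))\le\gamma\,\nu(B(b,r))\qquad\mbox{and}\qquad|Y\cap B(b,r+1)|\le m/k .$$
The second condition holds whenever $\nu(B(b,r+1))\le2\theta$, because then $|Y\cap B(b,r+1)|\le4\theta|Y|\le m/k$. The {\it mass} of the ball is $\nu(B(b,r))$. A good ball is {\it large} if its mass is at least $\theta/(2\kappa)$.

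Both of our algorithms follow the scheme below. They differ only in the threshold $m_0$ and in the way the ball in line 6 is found.

\medskip
\begin{center}
\framebox{\parbox{12.2cm}{\footnotesize
{\bf Algorithm} {\sc Reconstruction by Peeling}\\
{\bf Input:} The set $V$, the distance oracle, and a threshold $m_0\ge\Delta+1$\\
{\bf Output:} The edge set $E$\\[1mm]
\begin{tabular}{r@{\ }p{11cm}}
1. & Set $\cX:=\{V\}$ and $m:=n$.\\
2. & {\bf While} $m\ge km_0$ {\bf do}\\
3. & \quad Set $\cX':=\emptyset$. {\bf For} each $X\in\cX$ {\bf do}\\
4. & \qquad Set $Y:=X$ and $w(y):=1$ for all $y\in Y$.\\
5. & \qquad {\bf While} $|Y|>m/k$ {\bf do}\\
6. & \qquad\quad Find a good ball $B(b,r)$ for $\nu(y):=\frac12\bigl(\frac{w(y)}{w(Y)}+\frac1{|Y|}\bigr)$.\\
7. & \qquad\quad Add $Y\cap B(b,r+1)$ to $\cX'$ and set $Y:=Y\setminus B(b,r)$.\\
8. & \qquad\quad Multiply $w(y)$ by $1+\frac1{2\gamma}$ for all $y\in Y\cap L^{r+1}(b)$.\\
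9. & \qquad Add $Y$ to $\cX'$.\\
10. & \quad Set $\cX:=\cX'$ and $m:=m/k$.\\
11. & Query all pairs within each member of $\cX$ and return those at distance 1.
\end{tabular}}}
\end{center}
\medskip

An execution of lines 3--10 is a {\it phase}, and an execution of lines 6--8 is a {\it round}. A member of $\cX$ is {\it split} if at least one round is executed for it. Once the ball is known, a round needs only the at most $m$ queries of $b$ against $Y$.

\begin{lemma}\label{lm:peel}
Consider the rounds executed for one member $X$.
\begin{itemize}
\item[(i)] Every edge with both ends in $X$ has both ends in one of the sets added to $\cX'$.
\item[(ii)] The masses of the balls sum to at most $2\ln n+1$.
\item[(iii)] Every vertex of $X$ lies in $O(\log n)$ of the sets added to $\cX'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $xy$ be an edge in $X$. If neither end is ever removed from $Y$, the edge is covered in line 9. Otherwise consider the first round that removes an end, say $x\in B(b,r)$. Then both ends belong to $Y\cap B(b,r+1)$. This proves (i).

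Let $\Phi:=w(Y)\cdot|Y|$, and consider a round whose ball has mass $\alpha$. Suppose that it removes a fraction $\alpha_1$ of the weight $w(Y)$ and a fraction $\alpha_2$ of the vertices of $Y$, so that $\alpha_1+\alpha_2=2\alpha$. The vertices treated in line 8 carry a fraction at most $2\nu(B(b,r+1))\le2\gamma\alpha$ of $w(Y)$. Hence the round multiplies $\Phi$ by at most
$$(1-\alpha_1+\alpha)(1-\alpha_2)\le e^{-\alpha_1-\alpha_2+\alpha}=e^{-\alpha}.$$
Initially $\Phi\le n^2$, and $\Phi\ge1$ as long as $Y\ne\emptyset$. So the masses in all rounds but the last sum to at most $2\ln n$, which gives (ii).

Finally, $w(y)\le\Phi\le n^2$ for all $y\in Y$, so each weight is increased $O(\log n)$ times. Apart from the rounds that increase its weight, a vertex is put into exactly one set. This proves (iii).
\end{proof}

\begin{corollary}\label{cor:scheme}
The algorithm returns $E$. Throughout, $\cX$ is an $(m,\omega)$-cover with $\omega=\Os(1)$. In each phase $\Os(n/m)$ members are split, and for each of them at most $t:=\lceil8\kappa k(2\ln n+1)\rceil=\Os(1)$ rounds use a large ball. There are at most $\log n$ phases, and line 11 takes $\Os(nm_0)$ queries.
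\end{corollary}

\begin{proof}
By Lemma \ref{lm:peel} and the definition of a good ball, a phase turns an $(m,\omega)$-cover into an $(m/k,O(\omega\log n))$-cover. There are at most $\log n/\log k\le\sqrt{\log n/\log\log n}$ phases, so $\omega=\Os(1)$. The sizes of the members sum to at most $n\omega$, so at most $n\omega k/m$ of them have more than $m/k$ vertices. The bound $t$ follows from Lemma \ref{lm:peel}(ii). In line 11 we have $m<km_0$, and at most $n\omega m$ pairs are queried.
\end{proof}

\subsection{Local minima of the radius function}

Fix $Y$ and $\nu$ as in line 6. A nonnegative weight function $\mu$ on $Y$ is an {\it estimate} of $\nu$ if
$$|\mu(B)-\nu(B)|\le\tfrac12\max\{\nu(B),\theta/\kappa\}\qquad\mbox{for every ball } B.$$
For instance, $\nu$ is an estimate of itself. There are at most $n^2$ distinct balls, and $V$ is one of them. The definition gives $\frac12\le\mu(V)\le\frac32$ and, for every ball $B$,
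\begin{equation}\label{eq:est}
\mu(B)<\theta\ \Rightarrow\ \nu(B)<2\theta,\qquad\qquad
\mu(B)\ge\frac\theta\kappa\ \Rightarrow\ \nu(B)\ge\frac\theta{2\kappa}.
\end{equation}

For an integer-valued function $g$ on the support of $\mu$, let $R(g)$ be the least $r$ such that $\mu(\{y:g(y)\le r\})\ge\theta$. Clearly,
\begin{equation}\label{eq:quantile}
R(g')\le R(g)+e\quad\mbox{if } g'(y)\le g(y)+e \mbox{ for all $y$ with } g(y)\le R(g).
\end{equation}
The {\it radius function} of $\mu$ is
$$f(b):=R(d(b,\cdot))=\min\{r:\mu(B(b,r))\ge\theta\}.$$
It is evaluated by querying $b$ against the support of $\mu$. By \eqref{eq:quantile}, $|f(b)-f(b')|\le d(b,b')$. We call $b$ a {\it local minimum} if $f(b)\le f(b')$ for all $b'\in B(b,2)$.

\begin{lemma}\label{lm:local}
Given a local minimum of the radius function of an estimate of $\nu$, a large good ball can be found with $\Os(m)$ queries.
\end{lemma}

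\begin{proof}
Let $b$ be the local minimum and let $r:=f(b)$. Suppose first that $r\ge2$. The ball $B(b,r)$ is the union of the at most $\kappa$ balls $B(b',r-2)$ with $b'\in B(b,2)$. So one of them satisfies $\mu(B(b',r-2))\ge\theta/\kappa$. Since $f(b')\ge r$, we also have $\mu(B(b',r-1))<\theta$. By \eqref{eq:est},
$$\nu(B(b',r-2))\ge\theta/(2\kappa)\qquad\mbox{and}\qquad\nu(B(b',r-1))<2\theta .$$
As $\gamma=4\kappa$, the ball $B(b',r-2)$ is good and large. We find it by computing $B(b,2)$ from the current cover and querying each of its vertices against $Y$.

Now let $r\le1$. Then $|B(b,r)|\le\kappa$, so some single vertex, which is a ball of radius 0, has $\mu$-weight at least $\theta/\kappa$. By \eqref{eq:est}, a vertex $y$ of maximum $\nu$-weight satisfies $\nu(y)\ge\theta/(2\kappa)$. The ball $B(y,1)$ has at most $\Delta+1\le m/k$ vertices, and $\nu(B(y,1))\le(\Delta+1)\nu(y)$. Thus $B(y,0)$ is good and large.
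\end{proof}

\begin{corollary}\label{cor:descent}
Given an estimate of $\nu$ and a vertex $b_0$ with $f(b_0)\le\min f+e$, where $e\ge0$, a large good ball can be found with $\Os((e+1)m)$ queries.
\end{corollary}

\begin{proof}
Start at $b_0$. At the current vertex $b$, compute $B(b,2)$, evaluate $f$ on it, and move to a vertex of smaller value if there is one. Each step takes $\Os(m)$ queries. Since $f$ is integer-valued, we reach a local minimum after at most $e$ moves, and Lemma \ref{lm:local} applies.
\end{proof}

\section{Reconstruction algorithm for hyperbolic graphs}

For a base vertex $s$, let $h(x):=d(s,x)$ and $(x|y):=\frac12(h(x)+h(y)-d(x,y))$. The graph is {\it $\delta$-hyperbolic} \cite{Gr} if
$$(x|y)\ge\min\{(x|z),(z|y)\}-\delta\qquad\mbox{for all } s,x,y,z\in V.$$
We fix $s$ and a BFS-tree $T$ with root $s$, so that $h$ is known. The next lemma says that the radius function is almost minimized on a few root paths of $T$.

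\begin{lemma}\label{lm:hyp}
Let $G$ be $\delta$-hyperbolic, and let $\mu$ be an estimate of $\nu$ with support $S$. With at most $|S|^2$ queries one can find a vertex $b_0$ such that $f(b_0)\le\min f+4\delta+1$.
\end{lemma}

\begin{proof}
Query all pairs in $S$. For $x\in S$ and an integer $0\le j\le h(x)$, let $z_{x,j}$ be the ancestor of $x$ at depth $j$ in $T$, and define
$$g_{x,j}(y):=j+h(y)-2\min\{j,(x|y)\}\qquad(y\in S).$$
These functions are known without further queries. Choose $(x,j)$ minimizing $R(g_{x,j})$, and let $b_0:=z_{x,j}$.

For any pair $(x,j)$, the vertex $z=z_{x,j}$ satisfies $(z|x)=j$. Hence $(z|y)\ge\min\{j,(x|y)\}-\delta$, and
$$d(z,y)=j+h(y)-2(z|y)\le g_{x,j}(y)+2\delta .$$
By \eqref{eq:quantile}, $f(z_{x,j})\le R(g_{x,j})+2\delta$.

It remains to find a pair with $R(g_{x,j})\le\min f+2\delta+1$. Let $b$ minimize $f$, and let $S':=S\cap B(b,f(b))$. Choose $x\in S'$ maximizing $(b|x)$, and put $j:=\lfloor(b|x)\rfloor$. Then $0\le j\le\min\{h(b),h(x)\}$. For $y\in S'$ we have $j\ge(b|y)-\frac12$ and
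$$(x|y)\ge\min\{(x|b),(b|y)\}-\delta=(b|y)-\delta .$$
Therefore
$$g_{x,j}(y)\le h(b)+h(y)-2(b|y)+2\delta+1=d(b,y)+2\delta+1 .$$
By \eqref{eq:quantile}, $R(g_{x,j})\le f(b)+2\delta+1$.
\end{proof}

\begin{theorem}\label{th:hyp}
There is a randomized algorithm that reconstructs every connected $\delta$-hyperbolic graph of bounded degree with $\Os((\delta+1)n)$ distance queries, with high probability and in expectation. The algorithm does not need to know $\delta$.
\end{theorem}

\begin{proof}
Compute $T$ by Lemma \ref{lm:bfs}, and run {\sc Reconstruction by Peeling} with $m_0:=\Delta+1$. In each round, draw $q:=\lceil ck\log n\rceil$ independent vertices from $\nu$, and let $\mu$ be their empirical distribution. By \eqref{eq:bern} with $u=1/q$ and $\tau=\theta/\kappa$, it is an estimate of $\nu$ with high probability. Lemma \ref{lm:hyp} and Corollary \ref{cor:descent} then give a large good ball with $q^2+\Os((\delta+1)m)=\Os((\delta+1)m)$ queries. By Corollary \ref{cor:scheme}, a phase has $\Os(n/m)$ rounds, and the bound follows.
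\end{proof}

\begin{corollary}\label{cor:layer}
If $G$ has a layering partition whose clusters have diameter at most $\ell$, then $G$ can be reconstructed with $\Os((\ell+1)n)$ queries.
\end{corollary}

\begin{proof}
By \cite[Proposition 1]{ChDrNeRaVa}, there is a tree $H$ on $V$ with $d_H-2\le d\le d_H+\ell$. Trees are $0$-hyperbolic, and the products $(x|y)$ computed in $G$ and in $H$ differ by $O(\ell+1)$. So $G$ is $O(\ell+1)$-hyperbolic.
\end{proof}

The corollary applies to graphs of diameter $\ell$, and in particular gives $n^{1+o(1)}$ queries for every family of bounded-degree expanders. It also applies to graphs of treelength $\ell$, whose clusters have diameter at most $3\ell$ \cite{DoGa}.

\section{Reconstruction algorithm for arbitrary graphs of bounded degree}

In a general graph, the root paths of $T$ need not come close to a minimum of $f$. We start instead from the best of some random vertices. The pieces of Lemma \ref{lm:pieces} save a factor $\beta$ twice. First, their support vertices allow all members of the cover to share one table of distances. Second, the local search can examine a whole piece in each step, so that fewer random vertices are needed.

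\subsection{Heavy pieces and shared tables}

Let $\beta$ be an integer with $1\le\beta\le\sqrt n$, let $D:=(\Delta+1)\beta$, and fix a partition into pieces as in Lemma \ref{lm:pieces}. In a given round, a piece $P$ is {\it heavy} if $\nu(P)\ge1/\beta$. Set
$$p:=\min\Bigl\{1,\frac{ck\log n}{\beta}\Bigr\}\qquad\mbox{and}\qquad p':=\min\Bigl\{1,\frac{c\log n}{\beta^2}\Bigr\}.$$
A {\it table} consists of
\begin{itemize}
\item a set $\cP$ of pieces, each chosen with probability $p$;
\item a set $\Lambda$ of vertices, each chosen with probability $p'$;
\item the distances $d(a,\sigma(P))$ for all $a\in\Lambda$ and $P\in\cP$.
\end{itemize}
All random choices are independent. There are at most $n/\beta$ pieces, so with high probability both $\cP$ and $\Lambda$ have size $\Os(n/\beta^2)$. Building a table thus takes $\Os(n^2/\beta^4)$ queries.

\subsection{The algorithm}

The searches in lines 4 and 5 below are described in the proofs of Propositions \ref{pr:heavy} and \ref{pr:light}. The number $t$ is defined in Corollary \ref{cor:scheme}.

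\medskip
\begin{center}
\framebox{\parbox{12.2cm}{\footnotesize
{\bf Algorithm} {\sc Reconstruction with Support Vertices}\\
{\bf Input:} The set $V$, the distance oracle, and the integer $\beta$\\
{\bf Output:} The edge set $E$\\[1mm]
\begin{tabular}{r@{\ }p{11cm}}
1. & Compute a BFS-tree and cut it into pieces.\\
2. & Run {\sc Reconstruction by Peeling} with $m_0:=\Delta+\beta$, as follows.\\
3. & At the start of each phase, build $t$ new independent tables.\\
4. & {\sf Case 1:} {\bf If} a round has a heavy piece, {\bf then} search for a good ball from its support vertex.\\
5. & {\sf Case 2:} {\bf If} it is the $i$th round without a heavy piece for the current member $X$, {\bf then} search for a good ball using the $i$th table.
\end{tabular}}}
\end{center}

\subsection{Correctness of the algorithm}

\begin{theorem}\label{th:general}
For $\beta=\lceil n^{1/5}\rceil$, the algorithm {\sc Reconstruction with Support Vertices} reconstructs every connected graph of bounded degree with
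$$n^{6/5}\cdot2^{O(\sqrt{\log n\log\log n})}$$
distance queries, with high probability and in expectation.
\end{theorem}

The theorem rests on two propositions, one for each case of the algorithm.

\begin{proposition}\label{pr:heavy}
If a round has a heavy piece, then one can find either a good ball of mass at least $1/\beta$ with at most $m$ queries, or a large good ball with $\Os(\beta m)$ queries.
\end{proposition}

\begin{proposition}\label{pr:light}
Suppose that a round has no heavy piece, and that a table is available whose random choices are independent of $Y$ and $\nu$. Then, with high probability, a large good ball can be found with $\Os(\beta m)$ further queries.
\end{proposition}

\subsection{Proof of Proposition \ref{pr:heavy}}

Let $P$ be a heavy piece, and query $b:=\sigma(P)$ against $Y$. Since $P\subseteq B(b,D)$, we have $\nu(B(b,D))\ge1/\beta$. The total mass is 1, so there is an integer $r$ with $D\le r\le D+\lceil\log\beta\rceil$ such that
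$$\nu(B(b,r+1))\le2\nu(B(b,r)).$$
If $\nu(B(b,r+1))\le2\theta$, then $B(b,r)$ is a good ball of mass at least $1/\beta$. Otherwise take $\mu:=\nu$. Then $f(b)\le r+1=O(\beta)$. Since $f\ge0$, Corollary \ref{cor:descent} gives a large good ball with $\Os(\beta m)$ queries. \qed

\subsection{Proof of Proposition \ref{pr:light}}

Let $S$ be the set of vertices of $Y$ that lie in pieces of $\cP$. Define $\mu(y):=\nu(y)/p$ for $y\in S$, and $\mu(y):=0$ otherwise. We show in three lemmas that the radius function $f$ of $\mu$ is cheap to evaluate, that the table gives a good starting point, and that a local minimum is reached quickly from there.

\begin{lemma}\label{lm:sample}
With high probability, $\mu$ is an estimate of $\nu$. In that case, $f$ can be evaluated on all vertices of any one piece with $\Os(m)$ queries.
\end{lemma}

\begin{proof}
If $p=1$, then $\mu=\nu$. Let $p<1$. For a ball $B$, the value $\mu(B)$ has expectation $\nu(B)$ and is a sum of independent contributions of the pieces. As no piece is heavy, each contribution is at most $1/(p\beta)=1/(ck\log n)$. The first assertion follows from \eqref{eq:bern} with $\tau=\theta/\kappa=1/(4\kappa k)$ and a union bound over the balls.

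If $\mu$ is an estimate, then
$$\frac{|S|}{2|Y|}\le\nu(S)=p\,\mu(V)\le\frac{3p}2 .$$
So $|S|\le3pm$, and querying all vertices of a piece against $S$ takes at most $3pmD=\Os(m)$ queries.
\end{proof}

From now on we assume that $\mu$ is an estimate. Let $\varphi:=\min\{f(a):a\in\Lambda\}$.

\begin{lemma}\label{lm:start}
With high probability, $\Lambda\ne\emptyset$ and fewer than $\beta^2$ vertices $b$ satisfy $f(b)<\varphi$. A vertex $b_0$ with $f(b_0)\le\varphi+2D$ can be found from the table without further queries.
\end{lemma}

\begin{proof}
The function $f$ depends only on $\nu$ and $\cP$, so it is independent of $\Lambda$. Order the vertices by increasing value of $f$. The probability that $\Lambda$ misses the first $\beta^2$ of them is $(1-p')^{\beta^2}\le n^{-c}$. This proves the first assertion.

For $a\in\Lambda$, the function $g_a(y):=d(a,\sigma(y))$ on $S$ can be read from the table. By \eqref{eq:support} and \eqref{eq:quantile}, $|R(g_a)-f(a)|\le D$. So we may take for $b_0$ a vertex of $\Lambda$ minimizing $R(g_a)$.
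\end{proof}

Now perform the following search from $b_0$. At the current vertex $b_i$, compute $B(b_i,2)$ from the cover $\cX$, and evaluate $f$ on all pieces that meet $B(b_i,2)$. If the smallest value found is less than $f(b_i)$, let $b_{i+1}$ be a vertex attaining it. Otherwise stop; then $b_i$ is a local minimum. At most $\kappa$ pieces are examined in a step, so by Lemma \ref{lm:sample} a step takes $\Os(m)$ queries.

\begin{lemma}\label{lm:walk}
If the conclusions of Lemma \ref{lm:start} hold, the search visits at most $3D+\beta+2$ vertices.
\end{lemma}

\begin{proof}
The integers $f(b_0),f(b_1),\ldots$ are strictly decreasing, and the first is at most $\varphi+2D$. Hence at most $3D+1$ of them are at least $\varphi-D$.

For $i\ge1$, the vertex $b_i$ minimizes $f$ on its own piece. Since later values are smaller, the vertices $b_1,b_2,\ldots$ lie in distinct pieces. If $f(b_i)<\varphi-D$, then $f<\varphi$ on the whole piece of $b_i$, because the piece has diameter at most $D$. Each piece has at least $\beta$ vertices, and fewer than $\beta^2$ vertices satisfy $f<\varphi$. So there are fewer than $\beta$ indices $i\ge1$ with $f(b_i)<\varphi-D$.
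\end{proof}

Thus we reach a local minimum with $\Os(\beta m)$ queries, and Lemma \ref{lm:local} gives a large good ball. \qed

\subsection{Proof of Theorem \ref{th:general}}

The output is correct by Corollary \ref{cor:scheme}. Line 1 takes $O(n\log^2n)$ queries by Lemmas \ref{lm:bfs} and \ref{lm:pieces}.

Consider one phase, condition on everything that happened before it, and fix a member $X$ of the cover. Every round of {\sf Case 2} returns a large ball, so $X$ has at most $t$ such rounds and the $t$ tables suffice. The rounds of {\sf Case 1} involve no randomness, and the cover $\cX$ does not change during the phase. Hence the set $Y$ and the distribution $\nu$ in the $i$th round of {\sf Case 2} are determined by $X$ and the first $i-1$ tables. They are independent of the $i$th table, so Proposition \ref{pr:light} applies. Different members use the same tables, but we only take a union bound over the members and need no independence between them.

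By Propositions \ref{pr:heavy} and \ref{pr:light}, the rounds for $X$ are of two kinds. Those that return a ball of mass at least $1/\beta$ with $O(m)$ queries number at most $\beta(2\ln n+1)$, by Lemma \ref{lm:peel}(ii). The others return a large ball with $\Os(\beta m)$ queries, and there are at most $t=\Os(1)$ of them. So $X$ costs $\Os(\beta m)$ queries in all.

In each phase $\Os(n/m)$ members are split, which costs $\Os(n\beta)$ queries, and the tables cost $\Os(n^2/\beta^4)$ queries. There are at most $\log n$ phases, and the final step takes $\Os(nm_0)=\Os(n\beta)$ queries. The total is
$$\Os\Bigl(n\beta+\frac{n^2}{\beta^4}\Bigr),$$
which is $\Os(n^{6/5})$ for $\beta=\lceil n^{1/5}\rceil$. \qed

\section{Final remarks}

Both algorithms run in polynomial time. The constants in the lemmas depend polynomially on $\Delta$, and a phase multiplies $\omega$ by $O(\Delta^2\log n)$. If we take $k:=\lceil2^{\sqrt{\log n\log(\Delta\log n)}}\rceil$, the same proofs therefore give the bounds $n^{6/5+o(1)}$ and $(\delta+1)n^{1+o(1)}$ for all graphs of maximum degree $\Delta=n^{o(1)}$.

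Two questions remain open. The first is whether $n^{1+o(1)}$ queries suffice for all graphs of bounded degree. By Corollary \ref{cor:scheme} and Lemma \ref{lm:local}, it would be enough to find a local minimum of the radius function with $mn^{o(1)}$ queries on average over the rounds of a phase. The second is whether this can be done for planar graphs, or more generally for graphs excluding a metric relaxed minor in the sense of \cite{ChDrNeRaVa}. For these classes we have no bound better than Theorem \ref{th:general}.

\end{document}
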